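\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\Tr}{\mathrm{T}}
\newcommand{\Mu}{\mathrm{M}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\title[Extensions and the Dominance Order]{Extensions of Simple Modules for Symmetric Groups and the Dominance Order}
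\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if two simple modules $D^\lambda$ and $D^\mu$ of a symmetric group have a non-split extension, then $\lambda$ and $\mu$ are comparable in the dominance order. There is no restriction on the characteristic or on the partitions, and the result extends to all Hecke algebras of type $A$ at roots of unity. We also prove that the indices at which the partial sums of $\lambda$ and $\mu$ differ form an interval, and we obtain a further comparability condition from the ladders of each integer slope.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

One of the first facts in the representation theory of a reductive group is that two simple modules can only extend each other if their highest weights are comparable. The reason is that every such extension, or its dual, is a quotient of a Weyl module \cite[II.2.14]{Jan03}. The simple modules $D^\lambda$ of the symmetric group $\cS_n$ in characteristic $p$ are labelled by the $p$-regular partitions of $n$, and the dominance order makes the decomposition matrix triangular \cite{Jam78}. It is therefore natural to ask whether this order also controls the extensions.

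\begin{Question}\label{question}
If $\Ext^1_{\cS_n}(D^\lambda,D^\mu)\neq0$, must $\lambda$ and $\mu$ be comparable in the dominance order?
\end{Question}

The argument for reductive groups does not apply, since the modules for $\cS_n$ do not form a highest weight category. Nor does the answer transfer along the Schur functor: the extension groups for the general linear group embed in those for $\cS_n$, but they can be smaller. The relation between the two was studied by Kleshchev and Nakano \cite{KN01} and by Doty, Erdmann and Nakano \cite{DEN04}. The closest earlier result is due to Kleshchev and Sheth \cite{KS99}. For $p>2$ and partitions with at most $p-1$ parts, they proved that
\begin{equation}\label{KS}
\Ext^1_{\cS_n}(D^\lambda,D^\mu)\cong\Hom_{\cS_n}(\rad S^\lambda,D^\mu)\quad\text{unless $\lambda$ strictly dominates $\mu$},
\end{equation}
where $S^\lambda$ is the Specht module. This answers Question \ref{question} for those partitions. In some blocks, such as those of weight two in odd characteristic \cite{CT01}, the extensions are known outright. To our knowledge the general question has remained open for every prime. It is the off-diagonal counterpart of the Kleshchev--Martin conjecture that $\Ext^1_{\cS_n}(D^\lambda,D^\lambda)=0$ for $p>2$, for which see \cite{GKM22} and the proof in the recent preprint \cite{KM26}. We do not use that result.

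We answer Question \ref{question} affirmatively in every characteristic, including characteristic $2$, where \eqref{KS} is false. The result holds for all Hecke algebras of type $A$ at roots of unity. Our main result, Theorem \ref{main}, gives more: a module with simple head $D^\lambda$ and a composition factor $D^\mu$ always has a composition factor $D^\kappa$ with $\kappa\unlhd\lambda$ and $\kappa\unlhd\mu$. Thus the reverse dominance order is an adapted order in the sense of Dlab and Ringel \cite{DR92}.

Theorem \ref{split} rules out many comparable pairs as well. The two theorems together say that if $D^\lambda$ and $D^\mu$ are distinct and have a non-split extension, then $\mu-\lambda$ or $\lambda-\mu$ is a sum of simple roots with connected support in the Dynkin diagram.

The proofs use the residue sequences obtained by reading a diagram ladder by ladder. These go back to James \cite{Jam76} and to Lascoux, Leclerc and Thibon \cite{LLT96}, see also \cite{KNa10}. We allow the two-parameter ladders of Dimakis and Yue \cite{DY19}, Wang and Yue \cite{WY20}, and Millan Berdasco (see \cite{Fay22}). Extremal residue sequences are a familiar tool for quiver Hecke algebras, where they are usually compared lexicographically \cite{KR11}. The new ingredient is Lemma \ref{factor}: a permutation between two ladder sequences factors through a third sequence, in which each entry is placed on the lower of its two ladders. This produces a common lower bound in a partial order.

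Section \ref{secpre} fixes notation and collects the combinatorics of ladders. The factorization and the main theorem are in Section \ref{secmain}, and connectedness is proved in Section \ref{secsplit}. Section \ref{secslopes} treats the remaining slopes and gives an application to the Mullineux involution. Appendix \ref{app} contains examples and a question that we leave open.

\section{Preliminaries}\label{secpre}

Fix an integer $e\ge2$ and put $I=\mathbb{Z}/e\mathbb{Z}$. We identify a partition $\lambda$ with its set of \textit{boxes} $(r,c)$, where $r\geq 1$ and $1\le c\le\lambda_r$, and write $\lambda^{\Tr}$ for its transpose. The \textit{residue} of $(r,c)$ is $c-r\in I$. Put
$$\sigma_k(\lambda)=\lambda_1+\dots+\lambda_k.$$
For partitions of the same size, $\lambda\unlhd\mu$ means that $\sigma_k(\lambda)\le\sigma_k(\mu)$ for all $k$. A partition $\lambda$ is \textit{$e$-regular} if no nonzero part occurs $e$ or more times. Equivalently, for all $r,c\ge1$,
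\begin{equation}\label{regular}
(r+e-1,c)\in\lambda\ \Longrightarrow\ (r,c+1)\in\lambda.
\end{equation}
The \textit{residue sequence} of a standard tableau lists the residues of the boxes containing $1,2,\dots,n$. The group $\cS_n$ acts on $I^n$ by $(w\bi)_{w(k)}=i_k$. We write $s_k=(k,k+1)$, and $\ell$ for the length function.

\subsection{Hecke Algebras and Residue Sequences}

Let $F$ be a field and $q\in F^\times$, and suppose that $e$ is the least positive integer with $1+q+\dots+q^{e-1}=0$. Let $H$ be the Hecke algebra of $\cS_n$ over $F$, with generators $T_1,\dots,T_{n-1}$ satisfying $(T_k-q)(T_k+1)=0$ and the braid relations, and with basis $\{T_w\}$. For $q=1$ we have $H=F\cS_n$ and $e=\operatorname{char}F$. All modules are finite-dimensional. Every field is a splitting field for $H$ and $\Ext$ commutes with extension of scalars, so we assume that $F$ is algebraically closed. The facts recalled in this subsection can be found in \cite{DJ86,DJ87,Mat99}.

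The Jucys--Murphy elements are defined by $L_1=0$ and $L_{k+1}=q^{-1}(T_kL_kT_k+T_k)$. They generate a commutative subalgebra $\cL$. The element $T_k$ commutes with $L_j$ for $j\neq k,k+1$, and
$$T_kL_{k+1}-L_kT_k=L_{k+1}T_k-T_kL_k=1+(q-1)L_{k+1}.$$
By induction on the degree, every polynomial $g$ in $n$ variables satisfies
\begin{equation}\label{commute}
T_k\,g(L_1,\dots,L_n)-(s_kg)(L_1,\dots,L_n)\,T_k\in\cL.
\end{equation}

The eigenvalues of each $L_k$ are among the $e$ distinct scalars $[i]=1+q+\dots+q^{i-1}$, where $0\le i<e$. Choose polynomials $g_i(x)$ with $g_i\equiv\delta_{ij}$ modulo $(x-[j])^{n!}$ for all $i,j\in I$, and set
$$1_{\bi}=g_{i_1}(L_1)\cdots g_{i_n}(L_n)\in\cL\qquad(\bi\in I^n).$$
These are orthogonal idempotents, possibly zero, with sum $1$. They project onto the simultaneous generalized eigenspaces of $L_1,\dots,L_n$.

We use the Specht modules $S^\nu$ of Dipper and James, so that $S^{(n)}$ is the trivial module.

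\begin{Proposition}[\cite{DJ86,DJ87}]\label{standard}
Let $\nu$ be a partition of $n$.
\begin{enumerate}
\item If $\nu$ is $e$-regular, then $S^\nu$ has a simple head $D^\nu$. Each simple $H$-module arises in this way from exactly one $e$-regular partition.
\item If $D^\kappa$ is a composition factor of $S^\nu$, then $\nu\unlhd\kappa$.
\item The dimension of $1_{\bi}S^\nu$ is the number of standard tableaux of shape $\nu$ with residue sequence $\bi$.
\end{enumerate}
\end{Proposition}

Twisting $D^\lambda$ by the automorphism $T_k\mapsto q-1-T_k$ gives a simple module $D^{\lambda^{\Mu}}$, and $\Mu$ is the \textit{Mullineux involution}. For $q=1$ this twist is the tensor product with $\sgn$. We have
\begin{equation}\label{twist}
[S^\nu:D^\lambda]=[S^{\nu^{\Tr}}:D^{\lambda^{\Mu}}].
\end{equation}

\subsection{Ladders and Profiles}

Fix an integer $a$ with $1\le a\le e-1$, which we call the \textit{slope}. The \textit{height} of a box is
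$$\hgt(r,c)=a(r-1)+(e-a)(c-1).$$
Note that $\hgt(r,c)+a(c-r)\equiv0\pmod e$. A \textit{ladder} is the set of all boxes with a given height and a given residue. For $a=1$ these are the ladders of James, and only this case is needed for Theorems \ref{main} and \ref{split}.

\begin{Definition}
A \textit{label} is a pair $(h,i)$, with a \textit{height} $h\in\mathbb{Z}_{\ge0}$ and a \textit{residue} $i\in I$, such that $h+ai\equiv0\pmod e$. We order the labels totally by $\preceq$, comparing first their heights and then their residues as elements of $\{0,\dots,e-1\}$.

A \textit{profile} is a finite multiset of labels, of size $n$ unless stated otherwise. The \textit{word} $\bi_A$ of a profile $A$ is the sequence of residues of its labels, listed in increasing order. We write $1_A=1_{\bi_A}$. The profile $P(\nu)$ of a partition $\nu$ consists of the labels of its boxes.
\end{Definition}

\begin{Example}
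Let $e=3$, $a=1$ and $\nu=(4,2)$. The heights are $0,2,4,6$ in the first row and $1,3$ in the second, and the word of $P(\nu)$ is $(0,2,1,0,2,0)$.
\end{Example}

Different profiles may have the same word. Every $\bi\in I^n$ is the word of some profile, since we can give its entries strictly increasing heights in the required congruence classes. These heights can be taken larger than any given bound.

\begin{Definition}
For profiles $A$ and $B$ of the same size, we write $A\le B$ if there is a bijection from $A$ to $B$ which preserves residues and does not decrease heights.
\end{Definition}

Equivalently, for all $i\in I$ and $m\in\mathbb{Z}$, the profile $A$ has at most as many labels of residue $i$ and height greater than $m$ as $B$ has. Hence $\le$ is a partial order, and $A\cup C\le B\cup C$ implies $A\le B$. If $A<B$, then the sum of the heights in $A$ is smaller than that in $B$. In particular, every nonempty set of profiles has a minimal element.

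\begin{Lemma}\label{specht}
Let $\nu$ be a partition of $n$. Then $1_{P(\nu)}S^\nu\neq0$, and every profile $A$ with $1_AS^\nu\ne0$ satisfies $P(\nu)\le A$.
\end{Lemma}

\begin{proof}
Heights increase strictly along rows and columns. Numbering the boxes of $\nu$ in increasing order of their labels therefore gives a standard tableau with residue sequence $\bi_{P(\nu)}$. This proves the first assertion.

Let $A$ have labels $(h_1,i_1)\preceq\dots\preceq(h_n,i_n)$ and suppose $1_AS^\nu\neq0$. Take a standard tableau of shape $\nu$ with residue sequence $\bi_A$, and let $x_k$ be the box containing $k$. We show by induction that $\hgt(x_k)\le h_k$, which is clear for $k=1$. For $k>1$, some $x_j$ with $j<k$ is directly above or directly to the left of $x_k$. Since $a$ and $e-a$ are both smaller than $e$,
$$h_k\ge h_j\ge\hgt(x_j)>\hgt(x_k)-e.$$
Both $h_k$ and $\hgt(x_k)$ are congruent to $-ai_k$ modulo $e$, so $h_k\ge\hgt(x_k)$.
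\end{proof}

\subsection{Profiles and the Dominance Order}

In this subsection $a=1$.

\begin{Definition}
An integer $m$ is a \textit{cut} of a partition $\nu$ at row $k$ if every box $(r,c)$ with $r\le k$ and $\hgt(r,c)\le m$ belongs to $\nu$, and every box of $\nu$ below row $k$ has height at most $m$.
\end{Definition}

\begin{Lemma}\label{cut}
Let $\nu$ and $\mu$ be partitions of the same size, with $\mu$ being $e$-regular and $P(\nu)\le P(\mu)$.
\begin{enumerate}
\item We have $\nu\unlhd\mu$. In particular, distinct $e$-regular partitions have distinct profiles.
\item If $\sigma_k(\nu)=\sigma_k(\mu)$, then $\nu$ and $\mu$ have a common cut $m$ at row $k$, and they have equally many boxes of height greater than $m$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Fix $k\geq 1$ and put
$$m=\min_{r\le k}\hgt(r,\mu_r+1)-1.$$
We first check that $m$ is a cut of $\mu$ at row $k$. The condition on the first $k$ rows holds by the choice of $m$. Let $r\le k<r'$ with $\mu_{r'}>0$. The parts $\mu_r,\dots,\mu_{r'}$ take at most $\mu_r-\mu_{r'}+1$ values, each at most $e-1$ times. Therefore
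$$\hgt(r,\mu_r+1)-\hgt(r',\mu_{r'})=(e-1)(\mu_r-\mu_{r'}+1)-(r'-r)\ge1,$$
and so $\hgt(r',\mu_{r'})\le m$.

Let $z$ be the number of all boxes $(r,c)$ with $r\le k$ and height at most $m$. For a partition $\tau$, let $N(\tau)$ be the number of its boxes of height greater than $m$. Counting such boxes in the first $k$ rows only, we get $N(\tau)\ge\sigma_k(\tau)-z$, with equality exactly when $m$ is a cut of $\tau$ at row $k$. Hence
$$\sigma_k(\nu)-z\le N(\nu)\le N(\mu)=\sigma_k(\mu)-z,$$
and both assertions follow.
\end{proof}

\section{Products of Idempotents and the Main Theorem}\label{secmain}

We return to an arbitrary slope $a$. Let $A$ and $B$ be profiles with labels $\alpha_1\preceq\dots\preceq\alpha_n$ and $\beta_1\preceq\dots\preceq\beta_n$. If $w\in\cS_n$ satisfies $w\bi_A=\bi_B$, then $\alpha_k$ and $\beta_{w(k)}$ have the same residue for every $k$. In this case we define a profile
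$$C_w=\{\gamma_1,\dots,\gamma_n\},\qquad\gamma_k=\min(\alpha_k,\beta_{w(k)}).$$
By construction, $C_w\le A$ and $C_w\le B$.

\begin{Lemma}\label{factor}
Each $w$ with $w\bi_A=\bi_B$ has a factorization $w=vu$ with $\ell(w)=\ell(v)+\ell(u)$ and $u\bi_A=\bi_{C_w}$. If we put $\theta_w=1_BT_v\,1_{C_w}\,T_u1_A$, then
$$1_BH1_A=\sum_{w\,:\,w\bi_A=\bi_B}\theta_w\,\cL.$$
\end{Lemma}

\begin{proof}
Step 1. We construct the factorization.

Let $u$ be the permutation which sorts $\gamma_1,\dots,\gamma_n$ and keeps equal labels in their original order. Thus, for $k<l$, we have $u(k)<u(l)$ if and only if $\gamma_k\preceq\gamma_l$. Since $\gamma_k$ has the same residue as $\alpha_k$, we get $u\bi_A=\bi_{C_w}$.

Suppose that $k<l$ and $w(k)<w(l)$. Then $\alpha_k\preceq\alpha_l$ and $\beta_{w(k)}\preceq\beta_{w(l)}$, so $\gamma_k\preceq\gamma_l$ and $u(k)<u(l)$. In other words, every inversion of $u$ is an inversion of $w$. Hence $v=wu^{-1}$ satisfies $\ell(w)=\ell(v)+\ell(u)$, and $T_w=T_vT_u$.

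\medskip
Step 2. We filter $H$ by length.

Put $H_{\le d}=\sum_{\ell(w)\le d}T_w\cL$, with $H_{\le-1}=0$. By \eqref{commute}, any product of $d$ generators $T_k$ and of elements of $\cL$, in any order, lies in $H_{\le d}$. So $H_{\le d}H_{\le d'}\subseteq H_{\le d+d'}$. Also \eqref{commute} gives $T_k1_{\bi}-1_{s_k\bi}T_k\in\cL$, and therefore
\begin{equation}\label{move}
T_w1_{\bi}\equiv1_{w\bi}T_w\pmod{H_{\le\ell(w)-1}}
\end{equation}
for all $w$ and $\bi$.

\medskip
Step 3. We show by induction on $d$ that $1_BH_{\le d}1_A\subseteq\sum_w\theta_w\cL$.

Modulo $1_BH_{\le d-1}1_A$, the left side is spanned by the elements $1_BT_w1_Ax$ with $\ell(w)=d$ and $x\in\cL$. If $w\bi_A\neq\bi_B$, such an element is congruent to zero by \eqref{move}. If $w\bi_A=\bi_B$, we apply \eqref{move} to $u$ and obtain
$$1_BT_w1_Ax=1_BT_vT_u1_Ax\equiv1_BT_v1_{C_w}T_u1_Ax=\theta_wx.$$
This completes the induction. Since $H=H_{\le d}$ for large $d$, and $\theta_w\cL\subseteq1_BH1_A$, the lemma follows.
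\end{proof}

As an immediate consequence, for every $H$-module $M$,
\begin{equation}\label{meet}
1_BH1_AM\ne0\ \Longrightarrow\ 1_CM\neq0\text{ for some profile $C$ with $C\le A$ and $C\le B$.}
\end{equation}

\begin{Proposition}\label{least}
Let $D$ be a simple $H$-module.
\begin{enumerate}
\item Among the profiles $A$ with $1_AD\neq0$ there is a least one, denoted by $P(D)$.
\item If $D$ is a composition factor of $S^\nu$, then $P(\nu)\le P(D)$. Equality holds for at least one composition factor of $S^\nu$.
\item If $a=1$, then $P(D^\lambda)=P(\lambda)$ for every $e$-regular $\lambda$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) The set of such profiles is nonempty, so it has a minimal element $A$. Let $B$ be any element of the set. Since $D$ is simple, $1_BH1_AD=1_BD\neq0$. By \eqref{meet} the set contains some $C$ with $C\le A$ and $C\le B$. Minimality gives $C=A$, so $A\le B$.

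(2) Multiplication by an idempotent is exact. So $1_{P(D)}S^\nu\ne0$, and $P(\nu)\le P(D)$ by Lemma \ref{specht}. The same lemma gives $1_{P(\nu)}S^\nu\neq0$, so some composition factor $D'$ has $1_{P(\nu)}D'\ne0$. Then $P(D')\le P(\nu)$, and equality holds.

(3) By (2), $S^\lambda$ has a composition factor $D^\kappa$ with $P(D^\kappa)=P(\lambda)$. We have $\lambda\unlhd\kappa$ by Proposition \ref{standard}. Applying (2) to $S^\kappa$ gives $P(\kappa)\le P(D^\kappa)=P(\lambda)$, so $\kappa\unlhd\lambda$ by Lemma \ref{cut}. Hence $\kappa=\lambda$.
\end{proof}

\begin{Proposition}\label{adapted}
Let $D$ and $D'$ be simple $H$-modules.
\begin{enumerate}
\item If a module $M$ has simple head $D$ and a composition factor $D'$, then it has a composition factor $D''$ with $P(D'')\le P(D)$ and $P(D'')\le P(D')$.
\item If $\Ext^1_H(D,D')\neq0$, then $P(D)\le P(D')$ or $P(D')\le P(D)$.
\end{enumerate}
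\end{Proposition}

\begin{proof}
(1) Put $A=P(D)$ and $B=P(D')$. The subspace $1_AM$ is not contained in the unique maximal submodule of $M$, so $H1_AM=M$. Hence $1_BH1_AM=1_BM\neq0$. By \eqref{meet} there are a profile $C$ below both $A$ and $B$ and a composition factor $D''$ of $M$ with $1_CD''\neq0$. Then $P(D'')\le C$.

(2) A non-split extension with quotient $D$ and submodule $D'$ has simple head $D$. The module $D''$ given by (1) is either $D$ or $D'$.
\end{proof}

\begin{Theorem}[Main theorem]\label{main}
Let $\lambda$ and $\mu$ be $e$-regular partitions of $n$.
\begin{enumerate}
\item If an $H$-module has simple head $D^\lambda$ and a composition factor $D^\mu$, then it has a composition factor $D^\kappa$ with $\kappa\unlhd\lambda$ and $\kappa\unlhd\mu$.
\item If $\Ext^1_H(D^\lambda,D^\mu)\ne0$, then $\lambda\unlhd\mu$ or $\mu\unlhd\lambda$. More precisely, after possibly interchanging $\lambda$ and $\mu$, there is a bijection from the boxes of $\lambda$ to the boxes of $\mu$ which preserves residues and does not decrease $r+(e-1)c$.
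\end{enumerate}
\end{Theorem}

\begin{proof}
Take $a=1$ in Proposition \ref{adapted}. By Proposition \ref{least}(3), the profile of each simple module is the profile of its partition. By Lemma \ref{cut}(1), each inequality between these profiles implies the corresponding inequality in the dominance order.
\end{proof}

The same argument applies beyond simple modules. In the next statement, $M$ can be any nonzero quotient of $S^\lambda$, and $N$ any nonzero submodule of the dual of $S^\mu$.

\begin{Corollary}
Let $\lambda$ and $\mu$ be incomparable $e$-regular partitions. Suppose that $M$ has simple head $D^\lambda$ and only composition factors $D^\kappa$ with $\lambda\unlhd\kappa$, and that $N$ has simple socle $D^\mu$ and only composition factors $D^\kappa$ with $\mu\unlhd\kappa$. Then $\Ext_H^1(M,N)=0$.
\end{Corollary}

\begin{proof}
Take $a=1$ and let $0\to N\to E\to M\to0$ be exact. No composition factor of $E$ has a partition dominated by both $\lambda$ and $\mu$. So $1_{P(\mu)}H1_{P(\lambda)}E=0$ by \eqref{meet}, Proposition \ref{least} and Lemma \ref{cut}. The submodule $E'=H1_{P(\lambda)}E$ maps onto $M$. It is killed by $1_{P(\mu)}$, so it does not contain the socle of $N$. Hence $E=E'\oplus N$.
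\end{proof}

\begin{Corollary}
Let $q=1$ and $n\geq 2$. Let $X$ and $Y$ be simple modules for the alternating group $\mathcal{A}_n$ which occur in the restrictions of $D^\lambda$ and $D^\mu$ respectively. If $\Ext^1_{\mathcal{A}_n}(X,Y)\neq0$, then $\mu$ is comparable with $\lambda$ or with $\lambda^{\Mu}$.
\end{Corollary}

\begin{proof}
The two restrictions are semisimple by Clifford's theorem, so $\Ext^1_{\mathcal{A}_n}(D^\lambda,D^\mu)\neq0$. The module induced from the restriction of $D^\lambda$ has composition factors $D^\lambda$ and $D^\lambda\otimes\sgn$. Now apply Shapiro's lemma and Theorem \ref{main}.
\end{proof}

\section{Partitions That Split at a Row}\label{secsplit}

In this section $a=1$. We show that an extension cannot change a partition in two independent places.

\begin{Theorem}\label{split}
Let $\lambda$ and $\mu$ be $e$-regular partitions of $n$ with $\sigma_k(\lambda)=\sigma_k(\mu)$ for some $k$. If
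$$(\lambda_1,\dots,\lambda_k)\neq(\mu_1,\dots,\mu_k)\quad\text{and}\quad(\lambda_{k+1},\lambda_{k+2},\dots)\ne(\mu_{k+1},\mu_{k+2},\dots),$$
then $\Ext^1_H(D^\lambda,D^\mu)=0$.
\end{Theorem}

\begin{proof}
Suppose that $0\to D^\mu\to E\to D^\lambda\to0$ does not split. By Theorem \ref{main} the profiles $P(\lambda)$ and $P(\mu)$ are comparable. By Lemma \ref{cut}(2), $\lambda$ and $\mu$ have a common cut $m$ at row $k$, and they have the same number $s$ of boxes of height at most $m$. Call a label or a box \textit{low} if its height is at most $m$, and \textit{high} otherwise. Write
$$P(\lambda)=A'\cup A'',\qquad P(\mu)=B'\cup B'',$$
where $A',B'$ consist of the low labels and $A'',B''$ of the high labels.

\medskip
Step 1. We have $A'\neq B'$ and $A''\ne B''$. In particular $0<s<n$.

The two boxes in \eqref{regular} have the same height, so the low boxes of $\lambda$ form an $e$-regular partition, and likewise for $\mu$. If $A'=B'$, these two partitions are equal by Lemma \ref{cut}(1). All boxes of $\lambda$ and $\mu$ below row $k$ are low, so $\lambda$ and $\mu$ would agree below row $k$.

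Next consider the $e$-regular partitions $(\lambda_1,\dots,\lambda_k)$ and $(\mu_1,\dots,\mu_k)$. Since $m$ is a common cut, they have the same low boxes, and their high labels are $A''$ and $B''$. If $A''=B''$, they would be equal by Lemma \ref{cut}(1).

\medskip
Step 2. We pass to a tensor product of two algebras.

Let $H'$ be the subalgebra generated by $T_1,\dots,T_{s-1}$, which contains $L_1,\dots,L_s$. Let $H''$ be the subalgebra generated by $T_{s+1},\dots,T_{n-1}$ and $L_{s+1},\dots,L_n$. These two subalgebras commute. If $X$ is a profile of $s$ low labels and $Y$ is a profile of $n-s$ high labels, then $\bi_{X\cup Y}$ is the concatenation of $\bi_X$ and $\bi_Y$. Accordingly
$$1_{X\cup Y}=1'_X1''_Y,$$
where $1'_X\in H'$ is the product of the first $s$ factors $g_{i_j}(L_j)$ and $1''_Y\in H''$ is the product of the others.

Let $f$ be the sum of the idempotents $1_{\bi}$ over the set of all words $\bi$ of the form $\bi_{X\cup Y}$. Every element of $I^{n-s}$ occurs as some $\bi_Y$. Hence $f$ is the sum of the distinct idempotents $1'_X$, and $f\in H'$.

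If $1_CE\neq0$, then $C\ge P(\lambda)$ or $C\ge P(\mu)$ by Proposition \ref{least}, so $C$ has at most $s$ low labels. Now apply Lemma \ref{factor} to two profiles with exactly $s$ low labels each. The label $\gamma_j$ of $C_w$ is low whenever $j\le s$ or $w(j)\le s$. If $w$ does not preserve $\{1,\dots,s\}$, then $C_w$ has more than $s$ low labels, and $\theta_w$ acts as zero on $E$. If $w$ does preserve this set, then so do $u$ and $v$, because $\ell(w)=\ell(v)+\ell(u)$. In that case $\theta_w\cL\subseteq H'H''$.

It follows that $fHf$ and $fH'H''f$ have the same image in $\End_F(fE)$. So $fE$ is a module over
$$R=fH'f\otimes H'',$$
and its $R$-submodules are exactly its $fHf$-submodules.

\medskip
Step 3. The $R$-module $fE$ is a non-split extension of two simple modules.

The modules $fD^\lambda$ and $fD^\mu$ are nonzero, since they contain $1_{P(\lambda)}D^\lambda$ and $1_{P(\mu)}D^\mu$. Hence they are simple over $fHf$, and so over $R$. Suppose that $fD^\mu$ had a complementary submodule $N$ in $fE$. Then $HN$ would be a nonzero submodule of $E$ with $f(HN)=N$. It would not contain $D^\mu$, and $E$ would split.

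\medskip
Step 4. We derive a contradiction.

Since $F$ is algebraically closed, we can write
$$fD^\lambda\cong U'\otimes U'',\qquad fD^\mu\cong V'\otimes V'',$$
with $U',V'$ simple over $fH'f$ and $U'',V''$ simple over $H''$. By the K\"unneth formula,
$$\Ext^1_R(fD^\lambda,fD^\mu)\cong\bigl(\Ext^1(U',V')\otimes\Hom(U'',V'')\bigr)\oplus\bigl(\Hom(U',V')\otimes\Ext^1(U'',V'')\bigr).$$
This space is nonzero by Step 3, so $U'\cong V'$ or $U''\cong V''$.

For $X$ and $Y$ as in Step 2 we have $1_{X\cup Y}D^\lambda\cong1'_XU'\otimes1''_YU''$, and similarly for $D^\mu$. In particular, the four spaces $1'_{A'}U'$, $1''_{A''}U''$, $1'_{B'}V'$ and $1''_{B''}V''$ are nonzero.

If $U'\cong V'$, it follows that $1_{B'\cup A''}D^\lambda\neq0$ and $1_{A'\cup B''}D^\mu\neq0$. Proposition \ref{least} then gives
$$A'\cup A''\le B'\cup A''\quad\text{and}\quad B'\cup B''\le A'\cup B'',$$
so $A'=B'$. If $U''\cong V''$, then $1_{A'\cup B''}D^\lambda\neq0$ and $1_{B'\cup A''}D^\mu\neq0$, and in the same way $A''=B''$. Both conclusions contradict Step 1.
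\end{proof}

\begin{Corollary}\label{interval}
Let $\lambda\ne\mu$ and $\Ext^1_H(D^\lambda,D^\mu)\neq0$. After possibly interchanging $\lambda$ and $\mu$, there are integers $j\le l$ such that $\sigma_k(\lambda)<\sigma_k(\mu)$ for $j\le k\le l$, and $\sigma_k(\lambda)=\sigma_k(\mu)$ for all other $k$.
\end{Corollary}

\begin{proof}
We may assume $\lambda\unlhd\mu$ by Theorem \ref{main}. Let $j$ and $l$ be the first and last indices at which the partial sums differ. An equality at some $k$ between them would contradict Theorem \ref{split}.
\end{proof}

\section{Other Slopes and the Mullineux Involution}\label{secslopes}

Proposition \ref{adapted} gives one necessary condition for each slope $a=1,\dots,e-1$. We now write $P_a$ for $P$, and show how to read $P_a(D^\lambda)$ from the decomposition matrix. For this we need the following count.

\begin{Proposition}[\cite{Fay10,Fay22}]\label{count}
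The number of distinct profiles $P_a(\nu)$, as $\nu$ runs over the partitions of $n$, equals the number of $e$-regular partitions of $n$.
\end{Proposition}

In the terminology of \cite{Fay22}, partitions with the same profile are $(e,a)$-equivalent. Each equivalence class contains exactly one $(e,a)$-regular partition, that is, one with no hook of length $te$ and arm length $ta-1$ for any $t\geq 1$. By \cite{Fay10} these partitions form a crystal isomorphic to the crystal of $e$-regular partitions, which gives the count.

\begin{Proposition}\label{column}
Non-isomorphic simple modules have distinct profiles, and
$$P_a(D^\lambda)=\max\{P_a(\nu)\mid[S^\nu:D^\lambda]\neq0\}.$$
Moreover, $P_a(D^\lambda)$ depends only on $\lambda$, $e$ and $a$.
\end{Proposition}

\begin{proof}
By Proposition \ref{least}(2), the image of the map $D\mapsto P_a(D)$ contains the profile of every partition of $n$. By Proposition \ref{count}, the map is therefore a bijection onto the set of these profiles. Choose $\nu$ with $P_a(\nu)=P_a(D^\lambda)$. Then $S^\nu$ has a composition factor with this profile, and it must be $D^\lambda$. Together with the inequality in Proposition \ref{least}(2), this proves the formula.

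Let $D_0^\lambda$ be the simple module of the complex Hecke algebra at a primitive $e$-th root of unity. The decomposition matrix of $H$ is the product of the complex one and an adjustment matrix with nonnegative entries and ones on the diagonal \cite[Chapter 6]{Mat99}. The formula just proved thus gives $P_a(D^\lambda_0)\le P_a(D^\lambda)$. As $\lambda$ varies, both sides run once through the same set of profiles. Adding up all heights shows that equality holds for every $\lambda$.
\end{proof}

In particular, all of our conditions can be checked with the algorithm of \cite{LLT96}, without knowing any decomposition numbers in positive characteristic. When $e$ is even, the middle slope is compatible with transposition, and this has the following consequence.

\begin{Corollary}
If $e$ is even and $\lambda\neq\lambda^{\Mu}$, then $\Ext^1_H(D^\lambda,D^{\lambda^{\Mu}})=0$.
\end{Corollary}

\begin{proof}
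Take $a=e/2$, so that $\hgt(r,c)=\hgt(c,r)$. By Proposition \ref{column}, the sum of the heights in $P_a(D^\lambda)$ is the largest sum of heights of a partition $\nu$ with $[S^\nu:D^\lambda]\neq0$. By \eqref{twist}, this sum is the same for $\lambda$ and $\lambda^{\Mu}$. The profiles $P_a(D^\lambda)$ and $P_a(D^{\lambda^{\Mu}})$ are distinct and have the same sum of heights, so they are incomparable. Now apply Proposition \ref{adapted}.
\end{proof}

The hypothesis on $e$ is needed, as the trivial and sign modules of $\cS_3$ have a non-split extension in characteristic $3$.

\appendix

\section{Examples and a Remaining Question}\label{app}

In each row of the following table, $\lambda$ and $\mu$ lie in the same block and $\Ext^1_H(D^\lambda,D^\mu)=0$.

\begin{center}
\renewcommand\arraystretch{1.4}
\begin{tabular}{|c|c|c|l|}
\hline
$e$ & $\lambda$ & $\mu$ & Reason\\
\hline
$3$ & $(3,3)$ & $(4,1,1)$ & incomparable partitions\\
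\hline
$2$ & $(5,4)$ & $(6,2,1)$ & incomparable partitions\\
\hline
$2$ & $(8,6,3,1)$ & $(9,5,4)$ & Theorem \ref{split} with $k=2$\\
\hline
$2$ & $(11,10,9,5,4,3)$ & $(12,11,8,6,3,2)$ & incomparable profiles\\
\hline
\end{tabular}
\end{center}

\medskip
In the third row we have $P_1(\lambda)\le P_1(\mu)$, so Theorem \ref{split} excludes pairs that Theorem \ref{main} does not. In the fourth row the differences of the partial sums are $1,2,1,2,1,0$, so the conclusion of Corollary \ref{interval} holds. However, passing from $\lambda$ to $\mu$ replaces boxes of heights $10,7,7$ by boxes of heights $8,11,11$. The box of residue $0$ moves to a smaller height and the boxes of residue $1$ move to larger heights. So the bijection in Theorem \ref{main}(2) is a strictly stronger condition than dominance.

\begin{Example}
In characteristic $2$, Theorem \ref{main} covers extensions which do not occur inside the Specht modules of $\lambda$ and $\mu$. For $\cS_7$, the Specht modules $S^{(7)}$ and $S^{(5,2)}$ are both simple, and the permutation modules satisfy $M^{(5,2)}\cong M^{(6,1)}\oplus S^{(5,2)}$. By Shapiro's lemma,
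$$\dim\Ext^1_{\cS_7}(D^{(7)},D^{(5,2)})=\dim H^1(\cS_5\times\cS_2,F)-\dim H^1(\cS_6,F)=2-1=1.$$
\end{Example}

For odd $p$, formula \eqref{KS} suggests a finer statement than comparability, which our method does not decide.

\begin{Question}
Let $p>2$ and $\lambda\lhd\mu$, and suppose that $\Ext^1_{\cS_n}(D^\lambda,D^\mu)\neq0$. Must $D^\mu$ be a composition factor of $S^\lambda$?
\end{Question}

\end{document}
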